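\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\intr}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\title{Expanding 3-manifolds have exponential torsion homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how much torsion homology is forced by expansion in a Riemannian rational homology 3-sphere. The order of $H_1$ is at least exponential in the product of the volume and the three Cheeger constants, and we construct examples showing that this is optimal. The previous bound, due to Zung, was superpolynomial. We also show that bounded geometry and a uniform spectral gap on differential forms force torsion that is exponential in the volume. Along the way we answer Zung's question about the diameter of universal abelian covers.
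\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a Riemannian rational homology 3-sphere. If all cycles in $M$ are easy to fill with real chains, how large must $H_1(M,\Z)$ be? Ease of filling is measured by the Cheeger constants: every $i$-cycle of mass $1$ has a filling of mass about $1/h_i(M)$ or less. Here $h_0=2/\diam(M)$, $h_1$ is the stable isoperimetric constant for curves, and $h_2$ is the classical Cheeger constant. Zung \cite[Theorem 1.3]{Zung} proved that $|H_1(M,\Z)|$ grows faster than any power of the scale invariant quantity $h_0h_1h_2\vol(M)$. Our first result is that it grows exponentially.

\begin{theorem}\label{thm:exp}
There is a universal constant $c>0$ such that every Riemannian rational homology 3-sphere satisfies
$$|H_1(M,\Z)|\geq \exp\big(c\,h_0(M)h_1(M)h_2(M)\vol(M)-1\big).$$
More generally, if $M$ is covered by $k$ closed balls of radius $r$, then
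$$|H_1(M,\Z)|\geq \exp\big(c\,r^{-1}h_1(M)h_2(M)\vol(M)-k\big).$$
\end{theorem}

Apart from the value of $c$, this rate cannot be improved.

\begin{theorem}\label{thm:sharp}
There is a universal constant $C$ such that for every $R\geq1$ there is a Riemannian rational homology 3-sphere $M$ with
$$h_0(M)h_1(M)h_2(M)\vol(M)\geq R\qquad\text{and}\qquad |H_1(M,\Z)|\leq e^{CR}.$$
\end{theorem}

Our next result concerns spectral expansion. A metric has \emph{1-bounded geometry} if its sectional curvatures lie in $[-1,1]$ and its injectivity radius is at least $1$.

\begin{theorem}\label{thm:spectral}
Let $M$ be a rational homology 3-sphere of 1-bounded geometry. Suppose that the spectral gap of the Hodge Laplacian is at least $a$ on functions and at least $b$ on coexact 1-forms, where $a,b\in(0,1]$. Then, for a universal constant $c>0$,
$$\log|H_1(M,\Z)|\geq c\,\frac{a^{3/2}\,b}{\log(2/(ab))}\,\vol(M)-1.$$
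\end{theorem}

\begin{corollary}\label{cor:growth}
Let $M_i$ be rational homology 3-spheres of 1-bounded geometry with $\vol(M_i)\to\infty$ and with a uniform spectral gap on all differential forms. Then
$$0<\liminf_{i\to\infty}\frac{\log|H_1(M_i,\Z)|}{\vol(M_i)}\leq\limsup_{i\to\infty}\frac{\log|H_1(M_i,\Z)|}{\vol(M_i)}<\infty.$$
\end{corollary}

Such sequences exist by \cite[Theorem 1.2]{Zung}. Under the same hypotheses, \cite[Corollary 1.3.1]{Zung} gives superpolynomial growth. The passage from spectral gaps to Cheeger constants used there loses a factor of $\sqrt{\vol(M)}$, so even Theorem~\ref{thm:exp} would not give Corollary~\ref{cor:growth} by that route. We work with $L^2$ norms throughout instead.

The main new ingredient in the lower bounds is the existence of short representatives for homology classes. Its metric form answers \cite[Question 7.3]{Zung}.

\begin{theorem}\label{thm:diam}
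Let $Y$ be a compact, locally contractible length space with $H_1(Y,\Z)$ finite, and let $\widetilde Y$ be its universal abelian cover. If $Y$ is covered by $k$ closed balls of radius $r$, then
$$\diam(\widetilde Y)\leq Cr\,\big(k+\log|H_1(Y,\Z)|\big)$$
for a universal constant $C$. In particular, $\diam(\widetilde Y)\leq C\diam(Y)(1+\log|H_1(Y,\Z)|)$.
\end{theorem}

A wedge of projective planes shows that the logarithm is needed. To prove the theorem, we choose a maximal family of loops whose lattice of homological relations has no dense sublattice. A determinant count shows that the family is small. The vanishing of $b_1$ then implies that no quotient of the lattice is very sparse. Such a lattice has small covering radius, by work of Regev--Stephens-Davidowitz \cite{RS} and the slicing theorem of Klartag--Lehec \cite{KL}.

\subsection{Earlier work on torsion growth and diameters}
Zung related expansion to the diameter of the universal abelian cover \cite[Lemma 6.9]{Zung}, adapting Gromov's overlap argument \cite{Gromov}. Using scaling limits of transitive graphs \cite{BFT}, he bounded the ratio of diameters by $C_\delta|H_1|^\delta$ for every $\delta>0$. He also pointed out that a logarithmic bound would give exponential torsion, so the deduction of Theorem~\ref{thm:exp} from Theorem~\ref{thm:diam} is his. Rudd \cite{Rudd} recently extended the method to 2-complexes. He uses Zung's diameter bound in general, and a logarithmic bound for regular covers of a fixed complex with property $(\tau)$. For the analogous diameter problem for finite universal covers, posed by Petrunin, see Zamora \cite{Zamora}.

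Abdurrahman, Adve, Giri, Lowe and Zung \cite{AAGLZ} proved exponential torsion growth for hyperbolic rational homology spheres with a uniform gap on coexact 1-forms, assuming that $\pi_1$ has bounded rank. They also constructed arbitrarily large integer homology spheres with such a gap, so the gap on functions cannot be dropped from Corollary~\ref{cor:growth}. Bergeron--\c{S}eng\"un--Venkatesh \cite{BSV} obtain exponential growth, under spectral and homological hypotheses, for towers converging to $\mathbb H^3$. In such towers the gap on 1-forms tends to zero, so Corollary~\ref{cor:growth} does not apply to the Bergeron--Venkatesh conjecture \cite{BV}.

\subsection{Organization of the paper}
Section~\ref{sec:cheeger} collects facts about fillings and spectral gaps, and Section~\ref{sec:lattices} does the same for lattices. We prove Theorem~\ref{thm:diam} in Section~\ref{sec:diam}, and Theorems~\ref{thm:exp} and~\ref{thm:spectral} in Section~\ref{sec:overlap}. Section~\ref{sec:examples} contains the examples of Theorem~\ref{thm:sharp} and does not depend on Sections~\ref{sec:lattices}--\ref{sec:overlap}. Section~\ref{sec:questions} lists some open problems.

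\section{Cheeger constants and spectral gaps}\label{sec:cheeger}

The letters $c,C$ and the symbols $\lesssim,\gtrsim$ refer to positive universal constants. Throughout, $M$ is an oriented rational homology 3-sphere, so $H_2(M,\Z)=0$.

\subsection{Mass norms}
A chain in $M$ is a real chain that is simplicial in some subdivision of a smooth triangulation, and $\norm{\cdot}$ denotes its mass. We put $h_0(M)=2/\diam(M)$ and, for $i=1,2$,
$$\frac1{h_i(M)}=\sup_{\alpha}\ \inf_{\partial\beta=\alpha}\frac{\norm\beta}{\norm\alpha},$$
where $\alpha$ runs over nonzero $i$-cycles. By polyhedral approximation, Lipschitz chains and smooth currents give the same constants; see \cite[4.2]{Federer} and \cite[Proposition 2.2]{Zung}. We identify 3-chains with functions. Then $h_2(M)$ is the infimum of $\int|du|\big/\min_{t\in\R}\int|u-t|$ over nonconstant smooth functions $u$.

The following is \cite[Lemmas 6.1 and 6.2]{Zung}. We include the standard rounding proof.

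\begin{lemma}\label{lem:round}
Let $\alpha$ be an integer 1-cycle or 2-cycle that bounds an integer chain. For every real filling $F$ of $\alpha$ there is an integer filling of mass at most $\norm F$.
\end{lemma}
\begin{proof}
Let $S$ be an integer filling, and subdivide so that $S$ and $F$ are simplicial. If $\alpha$ is a 2-cycle, then $F=S+t[M]$ for some $t$. The mass of $S+t[M]$ is affine in $t$ between consecutive integers, so it is minimized at an integer.

If $\alpha$ is a 1-cycle, write $F=S+\partial f$. Consider the integer filling $S+\partial\lfloor f+\tau\rfloor$, with $\tau$ uniform in $[0,1]$. Its coefficient on a triangle $t$ is an integer at distance less than $1$ from $F_t$, and has mean $F_t$. It never has the opposite sign to $F_t$, so its absolute value has mean $|F_t|$. The mean mass is therefore $\norm F$.
\end{proof}

\subsection{$L^2$ norms}\label{subsec:l2}
In this subsection $M,a,b$ are as in Theorem~\ref{thm:spectral}. Fix a triangulation $X$ of $M$ whose simplices are $C$-bilipschitz to regular unit simplices; see \cite{BDG} and \cite[Section 3]{Zung}. Its vertex degrees are bounded, and its numbers of vertices and of tetrahedra are comparable to $\vol(M)$. We write $\norm\cdot_2$ for the $\ell^2$ norm of a simplicial chain or cochain. The next lemma is a known type of comparison; compare \cite[Proposition 3.2]{Zung}.

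\begin{lemma}\label{lem:discrete}\leavevmode
\begin{enumerate}
\item Every 0-cochain $f$ satisfies $\min_t\norm{f-t}_2^2\lesssim a^{-1}\norm{df}_2^2$.
\item Every 3-chain $u$ satisfies $\min_t\norm{u-t[M]}_2^2\lesssim a^{-1}\norm{\partial u}_2^2$.
\item For a real 1-cycle $z$, let $\mathcal Fz$ be the simplicial filling of least $\ell^2$ norm. Then $\mathcal F$ is linear and $\norm{\mathcal Fz}_2^2\lesssim b^{-1}\norm z_2^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), apply the Poincar\'e inequality of $M$ to the piecewise affine extension of $f$. For (2), let $f(v)$ be the value of $u$ on some tetrahedron containing $v$, and apply (1). This suffices because any two tetrahedra containing $v$ are joined by a gallery of bounded length in the star of $v$.

By duality, (3) follows if for every 1-cochain $\alpha$ we find $f$ with $\norm{\alpha-df}_2^2\lesssim b^{-1}\norm{d\alpha}_2^2$. Let $\mathcal W$ be the Whitney map from cochains to forms. It commutes with $d$ and is uniformly bounded on each simplex. The Hodge decomposition gives $\mathcal W\alpha=dg+\eta$ with $\norm\eta_{L^2}^2\lesssim b^{-1}\norm{d\alpha}_2^2$.

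On the closed star $S_v$ of a vertex $v$, define $f_v(v)=0$ and $f_v(w)=\alpha(vw)$. Then $\alpha-df_v$ vanishes on edges through $v$, and equals $d\alpha(vwx)$ on any other edge $wx$ of $S_v$. So the numbers $\eps_v=\norm{d(g-\mathcal Wf_v)}_{L^2(S_v)}$ satisfy $\sum_v\eps_v^2\lesssim b^{-1}\norm{d\alpha}_2^2$. There are finitely many combinatorial types of stars, so the Poincar\'e inequality on $S_v$ gives a number $f(v)$ with
$$\norm{g-\mathcal Wf_v-f(v)}_{L^2(S_v)}\lesssim\eps_v.$$
On a tetrahedron containing an edge $vw$, the affine function $\mathcal Wf_v+f(v)-\mathcal Wf_w-f(w)$ thus has $L^2$ norm $\lesssim\eps_v+\eps_w$. Its value at $w$ is $(\alpha-df)(vw)$, and obeys the same bound. Now square and sum over edges.
\end{proof}

\begin{lemma}\label{lem:net}
For each integer $\rho\geq1$ there is a set of at most $1+C\vol(M)e^{-c\sqrt a\rho}$ vertices such that every vertex of $X$ is within graph distance $2\rho$ of the set.
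\end{lemma}
\begin{proof}
Call a ball \emph{small} if it contains at most half of the vertices. If $f$ is supported in a small ball, Lemma~\ref{lem:discrete}(1) gives $\norm f_2^2\lesssim a^{-1}\norm{df}_2^2$. Apply this to the function that equals $1$ on $B(v,j)$ and decreases linearly to $0$ at distance $j+q$ from $v$. If $B(v,j+q)$ is small, we get $|B(v,j)|\lesssim a^{-1}q^{-2}|B(v,j+q)|$. With $q=\lceil Ca^{-1/2}\rceil$, it follows that a small ball of radius $\rho$ has at least $2^{\lfloor\rho/q\rfloor}$ vertices. Take the centres of a maximal disjoint family of balls of radius $\rho$. At most one of these balls is not small.
\end{proof}

The gap on functions also gives a substitute for Lemma~\ref{lem:round}.

\begin{lemma}\label{lem:round2}
Let $F$ be a real 2-chain of $X$ such that $\partial F$ bounds an integer chain. Then there is a real 3-chain $u$ such that $F-\partial u$ is integral and $\norm u_2^2\lesssim a^{-1}\norm F_2^2$.
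\end{lemma}
\begin{proof}
Write $F=S+\partial f$ with $S$ integral, and let $\psi=e^{2\pi if}$, a function on tetrahedra. Across a triangle $t$ it jumps by at most $2\pi|F_t|$. Lemma~\ref{lem:discrete}(2), applied to real and imaginary parts, gives $w\in\mathbb C$ with $\norm{\psi-w}_2^2\lesssim a^{-1}\norm F_2^2$. Let $e^{2\pi i\tau}$ be a point of the unit circle nearest to $w$. Let $u\equiv f-\tau\pmod 1$ take values in $[-\frac12,\frac12]$. Then $F-\partial u$ is integral, and $4|u|\leq|\psi-e^{2\pi i\tau}|\leq2|\psi-w|$ pointwise.
\end{proof}

\section{Sparse lattices}\label{sec:lattices}

A \emph{lattice} $L$ is a discrete subgroup of a Euclidean space. Its determinant $\det L$ and its covering radius $\mu(L)$ are computed in $\spn L$, and the zero lattice has determinant $1$. A sublattice $L'$ is \emph{primitive} if $L'=L\cap\spn L'$. In that case the \emph{quotient} $L/L'$ is the projection of $L$ orthogonal to $L'$, and
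\begin{equation}\label{eq:quot}
\det L=\det L'\,\det(L/L'),\qquad \mu(L)^2\leq\mu(L')^2+\mu(L/L')^2.
\end{equation}
The inequality comes from approximating a point first in the quotient and then in $L'$. The following notions belong to the reduction theory of Harder--Narasimhan, Stuhler and Grayson \cite{Grayson}.

\begin{definition}
The \emph{slope} of a nonzero lattice is $\sigma(L)=(\det L)^{1/\rk L}$. A lattice is \emph{$\theta$-sparse} if all its nonzero sublattices have slope at least $\theta$. A nonzero lattice $L$ is \emph{semistable} if it is $\sigma(L)$-sparse.
\end{definition}

Nonzero vectors of a $\theta$-sparse lattice have length at least $\theta$. A nonzero lattice $L$ has only finitely many sublattices of determinant below a given bound. So it has a sublattice of least slope, which is primitive and semistable, and a quotient $Q$ of greatest slope. Quotients of $Q$ are quotients of $L$, so \eqref{eq:quot} shows that $Q$ is semistable too.

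We need one deep fact about lattices.

\begin{theorem}[{\cite[Theorem 6.7]{RS} and \cite{KL}}]\label{thm:RS}
Every semistable lattice satisfies $\mu(L)\leq C\sigma(L)\sqrt{\rk L}$.
\end{theorem}

Indeed, Regev and Stephens-Davidowitz bound the covering radius of a semistable lattice of rank $n$ and determinant $1$ by $\sqrt{3n}$ times the supremum of the isotropic constants of symmetric convex bodies of dimension at most $n$. Klartag and Lehec prove that isotropic constants are universally bounded. The combination is recorded in \cite[Lemma 72]{RR}.

\begin{corollary}\label{cor:cover}
If every nonzero quotient of $L$ has slope at most $6$, then $\mu(L)^2\lesssim\rk L$.
\end{corollary}
\begin{proof}
We show by induction on the rank that $\mu(L)^2\leq36C^2\rk L$, with $C$ as in Theorem~\ref{thm:RS}. A sublattice $L'$ of least slope is semistable, with $\sigma(L')\leq\sigma(L)\leq6$. Apply Theorem~\ref{thm:RS} to $L'$, the induction hypothesis to $L/L'$, and \eqref{eq:quot}.
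\end{proof}

The next lemma gives two ways to enlarge a sparse lattice.

\begin{lemma}\label{lem:extend}
Let $L$ be 2-sparse, and let $v$ be a vector at distance at least $1$ from $\spn L$. Then $L+\Z v$ is 2-sparse in each of the following cases:
\begin{enumerate}
\item $v$ is at distance at least $2$ from $\spn L$;
\item $L$ has a 4-sparse quotient $Q$ such that the orthogonal projection of $v$ to $\spn Q$ is at distance at least $2$ from $Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $L^+=L+\Z v$. It is enough to find a primitive sublattice $L'\subset L^+$ such that $L'$ and $L^+/L'$ are 2-sparse. Indeed, for any sublattice $\Lambda\subset L^+$, orthogonal projection maps $\Lambda/(\Lambda\cap L')$ injectively into $L^+/L'$ without increasing lengths. So \eqref{eq:quot} gives $\det\Lambda\geq2^{\rk\Lambda}$.

In case (1), take $L'=L$. In case (2), take $L'$ with $Q=L/L'$. Then $L^+/L'=Q+\Z\bar v$, where the image $\bar v$ of $v$ is at distance at least $1$ from $\spn Q$. Let $\Lambda\subset Q+\Z\bar v$ have rank $j\geq1$. We may assume that $\Lambda\not\subset Q$. If $j\geq2$, then
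$$\det\Lambda\geq\det(\Lambda\cap Q)\geq4^{j-1}\geq2^j.$$
If $j=1$, then $\Lambda$ is generated by $n\bar v+q$ with $n\geq1$ and $q\in Q$. For $n\geq2$, the component of this vector orthogonal to $Q$ has length at least $2$. For $n=1$, its component in $\spn Q$ has length at least $2$ by hypothesis.
\end{proof}

\section{Short paths in the universal abelian cover}\label{sec:diam}

We first prove a combinatorial form of Theorem~\ref{thm:diam}. It also controls the $\ell^2$ norm of a path, which we need for Theorem~\ref{thm:spectral}. The choice of $B$ in the proof is modelled on the use of maximal dissociated sets in additive combinatorics.

\begin{prop}\label{prop:short}
Let $X$ be a finite connected $\Delta$-complex with $N=|H_1(X,\Z)|$ finite, and let $\widetilde X$ be its universal abelian cover. Let $r\geq1$ be an integer, and suppose that every vertex of $X$ is within graph distance $r$ of one of $k$ given vertices. Then any two vertices of $\widetilde X$ are joined by an edge path of length $\lesssim r(k+\log N)$ whose projection, viewed as a 1-chain $\gamma$ of $X$, satisfies
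$$\norm\gamma_2^2\lesssim r(k+\log N).$$
\end{prop}
\begin{proof}
The $k$ given vertices can be connected using $k-1$ paths of length at most $2r+1$. So they lie in a tree $T_0$ with at most $3rk$ edges. Extend $T_0$ to a spanning tree $T$ in which every vertex is within distance $r$ of $T_0$. Give $C_1(X,\R)$ the Euclidean norm
$$|x|^2=\sum_{e\notin T}x_e^2+\frac1{8r}\sum_{e\in T}x_e^2.$$
For a set $B$ of edges outside $T$, let $Z_B$ be the lattice of integer cycles supported on $T\cup B$. It has a basis of fundamental cycles $z_e=e+t_e$ for $e\in B$, where $t_e$ is a path in $T$. Let
$$L_B=\ker\big(Z_B\to H_1(X,\Z)\big),$$
a sublattice of index at most $N$. Choose $B$ maximal subject to the condition that $L_B$ is 2-sparse; the empty set satisfies this condition. Put $m=|B|$.

\medskip\noindent\textbf{Step 1: $m\leq k+5\log N$.}
Let $P$ be the matrix with columns $t_e$ for $e\in B$. It has at most $\ell=3rk+2rm$ nonzero rows. It is a network matrix, so all its minors are $0$ or $\pm1$ \cite[Section 19.3]{Schrijver}. By the Cauchy--Binet formula,
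$$(\det Z_B)^2=\det\Big(I+\frac{P^{\mathsf T}P}{8r}\Big)\leq\sum_j\binom mj\binom\ell j(8r)^{-j}\leq2^me^{\ell/(8r)}.$$
Hence $4^m\leq(\det L_B)^2\leq N^2\,2^me^{3k/8+m/4}$. The claim follows because $\log2-\frac14>\frac25$.

\medskip\noindent\textbf{Step 2: $Z_B$ surjects onto $H_1(X,\Z)$.}
Otherwise, for some edge $e\notin T\cup B$, the class of $z_e$ has order $j\geq2$ modulo the image of $Z_B$. Then $L_{B\cup\{e\}}=L_B+\Z v$, where $v$ has coefficient $j$ on $e$. This lattice is 2-sparse by Lemma~\ref{lem:extend}(1), contradicting maximality.

\medskip\noindent\textbf{Step 3: every nonzero quotient of $L_B$ has slope at most $6$.}
Suppose not, and let $Q$ be a quotient of greatest slope. It is semistable, hence 6-sparse. Let $\Pi:C_1(X,\R)\to\spn Q$ be the orthogonal projection, so that $\Pi(L_B)=Q$. We will use $\Pi$ to build a nontrivial real cohomology class.

By Step 2, for each edge $e$ there is an integer chain $u_e$ supported on $T\cup B$ such that $e-u_e$ bounds an integer 2-chain. We are free to add elements of $L_B$ to $u_e$. For $e\in T\cup B$ we take $u_e=e$, so $|\Pi u_e|\leq1$. For $e\notin T\cup B$ we have
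$$L_{B\cup\{e\}}=L_B+\Z(e-u_e).$$
The vector $e-u_e$ is at distance at least $1$ from $\spn L_B$, and $\Pi e=0$. By maximality and Lemma~\ref{lem:extend}(2), $\Pi u_e$ is at distance less than $2$ from $Q$. We may therefore choose $u_e$ with $|\Pi u_e|<2$.

Define a 1-cochain $\phi$ with values in $\spn Q$ by $\phi(e)=\Pi u_e$. If a triangle $t$ has boundary $e_0-e_1+e_2$, then $u_{e_0}-u_{e_1}+u_{e_2}\in L_B$. So $\phi(\partial t)$ is a vector of $Q$ of length less than $6$, and must vanish. Thus $\phi$ is a cocycle. Since $b_1(X)=0$, it vanishes on all cycles. But $\phi$ agrees with $\Pi$ on $L_B$, and $\Pi(L_B)=Q\neq0$. This is a contradiction.

\medskip\noindent\textbf{Step 4: the path.}
Step 3 and Corollary~\ref{cor:cover} give $\mu(L_B)^2\lesssim m$. Since $L_B$ and $Z_B$ have the same span, Step 2 shows that every homology class has a representative $z\in Z_B$ with
$$\norm z_2^2\leq8r|z|^2\lesssim rm.$$
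Let $\tilde p,\tilde q$ be vertices of $\widetilde X$ over $p,q$, and let $\gamma_0$ be the projection of any path from $\tilde p$ to $\tilde q$. Let $t$ be the path in $T$ from $p$ to $q$, which has at most $3rk+2r$ edges. Choose $z$ as above in the class of $\gamma_0-t$, and set $\gamma=t+z$. Since $\gamma$ is integral, $\norm\gamma_1\leq\norm\gamma_2^2\lesssim r(k+m)$.

Let $X_0$ be the union of $T_0$, of $B$, and of the paths in $T$ leading to $T_0$ from $p$, $q$ and the endpoints of the edges in $B$. This is a connected graph with $\lesssim r(k+m)$ edges, and it supports $\gamma$. Take $|\gamma_e|$ copies of each edge $e$, directed according to the sign of $\gamma_e$, and add each edge of $X_0$ once in each direction. The resulting directed graph has an Euler path from $p$ to $q$. This path has length $\lesssim r(k+m)$ and equals $\gamma$ as a chain. Since $\gamma$ is homologous to $\gamma_0$, the lift of the path starting at $\tilde p$ ends at $\tilde q$. Step 1 completes the proof.
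\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diam}]
Let $A=H_1(Y,\Z)$, and let $\widetilde P\subset\widetilde Y$ be the preimage of the set of centres. The open balls $U_x$ of radius $2r$ about the points $x\in\widetilde P$ cover $\widetilde Y$. Let $\widetilde X$ be the connected 2-dimensional $\Delta$-complex whose simplices are the ordered tuples in $\widetilde P$, with repetitions allowed, having pairwise distances less than $4r$. The group $A$ acts freely on it, and $X=\widetilde X/A$ has at most $k$ vertices.

Given a path in $\widetilde Y$ from $x\in\widetilde P$ to $y\in\widetilde P$, cut it into arcs lying in balls $U_{x_0},\dots,U_{x_n}$ with $x_0=x$ and $x_n=y$. This gives an edge path $x_0\dots x_n$. Three centres whose balls share a point span a triangle, so the usual Lebesgue number argument shows that the homotopy class of the edge path depends only on that of the original path. The construction is equivariant, and each edge $(x,y)$ arises from a shortest path from $x$ to $y$. We obtain a surjection $\pi_1(Y)\to\pi_1(X)$ compatible with the monodromy maps to $A$. Hence $H_1(X,\Z)=A$, and $\widetilde X$ is the universal abelian cover of $X$.

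Proposition~\ref{prop:short}, applied with radius $1$ and all the vertices of $X$, bounds the graph diameter of $\widetilde X$ by $C(k+\log|A|)$. Therefore $\diam(\widetilde Y)\leq2r+4rC(k+\log|A|)$.
\end{proof}

\section{From short paths to torsion homology}\label{sec:overlap}

Let $X$ be a triangulation of $M$, and let $\pi:\widetilde X\to X$ be its universal abelian cover. As in \cite[Lemma 6.9]{Zung}, we try to build an integral chain homotopy $H$ from $\pi$ to a constant map. The attempt has to fail in the top dimension.

\begin{lemma}\label{lem:overlap}
Suppose that homomorphisms $H:C_i(\widetilde X,\Z)\to C_{i+1}(M,\Z)$, $i=1,2$, satisfy $\partial Ht=\pi t-H\partial t$ for every triangle $t$. Then, for some tetrahedron $s$, the chain $\pi s-H\partial s$ is a nonzero integer multiple of $[M]$.
\end{lemma}
\begin{proof}
Each $\pi s-H\partial s$ is an integer 3-cycle. Their sum over the coherently oriented tetrahedra of $\widetilde X$ is $\deg(\pi)[M]\neq0$.
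\end{proof}

\subsection{Expansion in the mass norm}
\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Let $D=\diam(\widetilde M)$, and choose $X$ so that all simplices of positive dimension have mass at most $\eps$. Fix a vertex $\tilde p$ of $\widetilde X$. For each vertex $v$ of $\widetilde X$, let $Hv$ be the projection of a path from $\tilde p$ to $v$ of length at most $D+\eps$.

For an edge $e$, the cycle $\pi e-H\partial e$ is the projection of a loop in $\widetilde M$, so it bounds over $\Z$. By Lemma~\ref{lem:round}, it has an integer filling $He$ of mass at most $2D/h_1+O(\eps)$. For a triangle $t$, the integer 2-cycle $\pi t-H\partial t$ likewise has an integer filling $Ht$ of mass at most $6D/(h_1h_2)+O(\eps)$. Applying Lemma~\ref{lem:overlap} and letting $\eps\to0$, we get $h_1h_2\vol(M)\leq24D$. Theorem~\ref{thm:diam} now gives
$$h_1h_2\vol(M)\lesssim r\big(k+\log|H_1(M,\Z)|\big).$$
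This is the second assertion. For the first, take $k=1$ and $r=\diam(M)=2/h_0$.
\end{proof}

\subsection{Spectral expansion}
\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
Use the triangulation of Section~\ref{subsec:l2}, and write $V=\vol(M)$ and $N=|H_1(M,\Z)|$. For an integer $\rho\geq1$ to be chosen below, put
$$D=\rho\big(1+\log N+Ve^{-c\sqrt a\rho}\big),$$
with $c$ as in Lemma~\ref{lem:net}. Fix a vertex $\tilde p$ of $\widetilde X$. By that lemma and Proposition~\ref{prop:short}, for every vertex $v$ there is a path from $\tilde p$ to $v$ whose projection $Hv$ satisfies $\norm{Hv}_2^2\lesssim D$.

For an edge $e$ of $\widetilde X$, the cycle $z_e=\pi e-H\partial e$ bounds over $\Z$, and $\norm{z_e}_2^2\lesssim D$. Lemmas~\ref{lem:discrete}(3) and~\ref{lem:round2} give a real 3-chain $u_e$ such that
$$He:=\mathcal Fz_e-\partial u_e\ \text{ is integral,}\qquad\norm{u_e}_2^2\lesssim\frac D{ab}.$$
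Extend $z$, $u$ and $H$ linearly to 1-chains. For a triangle $t$ we have $z_{\partial t}=\partial\pi t$. Since $\mathcal F$ is linear, the contributions of the long paths cancel:
$$\pi t-H\partial t=(\pi t-\mathcal F\partial\pi t)+\partial u_{\partial t}.$$
The term in parentheses is the orthogonal projection of $\pi t$ to the space of 2-cycles, so its norm is at most $1$. By Lemma~\ref{lem:discrete}(2), it equals $\partial g_t$ for a 3-chain $g_t$ with $\norm{g_t}_2^2\lesssim1/a$.

The 3-chain $g_t+u_{\partial t}$ has the integral boundary $\pi t-H\partial t$, so all its coefficients have the same fractional part. Let $Ht$ be obtained by rounding them to the nearest integer, with ties rounded up. This changes the chain by a multiple of $[M]$ and at most doubles its norm. Thus $\partial Ht=\pi t-H\partial t$ and $\norm{Ht}_2^2\lesssim D/(ab)$. Lemma~\ref{lem:overlap} gives $V\lesssim\norm{[M]}_2^2\lesssim D/(ab)$. That is, for a universal constant $C_1$,
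$$abV\leq C_1\rho\,(1+\log N)+C_1\rho\,e^{-c\sqrt a\rho}\,V.$$
Take $\rho=\lceil C_2a^{-1/2}\log(2/(ab))\rceil$. If the universal constant $C_2$ is large enough, the last term is at most $abV/2$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
The lower bound follows from Theorem~\ref{thm:spectral}. The upper bound is standard. The order of $H_1(X,\Z)$ divides every minor of $\partial:C_2(X)\to C_1(X)$ of size $\rk\partial$. By Hadamard's inequality it is at most $3^{(\rk\partial)/2}$, and $\rk\partial\lesssim\vol(M)$.
\end{proof}

\section{Expanders with the least possible torsion}\label{sec:examples}

In this section we prove Theorem~\ref{thm:sharp}. The manifold will contain a handlebody $\Omega$ modelled on an expander graph. At the end we inflate $\Omega$, so that areas and volumes elsewhere become negligible. The complement of $\Omega$ may therefore be very complicated. Its job is to keep the diameter bounded while ensuring that loops have fillings with little area inside $\Omega$.

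\begin{prop}\label{prop:model}
For each $n=2^m$ with $m\geq2$ there are a Riemannian rational homology 3-sphere $(M,g_0)$, a smooth handlebody $\Omega\subset M$ and a number $C_M$ with the following properties. We write $W=M\setminus\intr\Omega$.
\begin{enumerate}
\item $|H_1(M,\Z)|\leq2^{12n}$ and $\diam(M,g_0)\lesssim1$.
\item $\vol(\Omega)\gtrsim n$, and $\int_\Omega|u|\lesssim\int_\Omega|du|$ for every function $u$ with mean zero on $\Omega$.
\item Every real 1-cycle $\gamma$ has a filling $F_\Omega+F_W$, with $F_\Omega$ supported in $\Omega$ and $F_W$ supported in $W$, such that $\norm{F_\Omega}\lesssim\norm\gamma$ and $\norm{F_W}\leq C_M\norm\gamma$.
\end{enumerate}
\end{prop}

No control on $C_M$ is needed. All other constants are independent of $m$.

\subsection{A tower of graphs}
Let $G_0$ be the graph with two vertices joined by three edges, coloured $1,2,3$. Fix a tower of double covers $G_0\leftarrow G_1\leftarrow\cdots$ that is an expander family. For instance, the graph of the cube is a $(\Z/2)^2$-cover of $G_0$ and is a bipartite Ramanujan graph, and every cubic bipartite Ramanujan graph has a double cover of the same kind \cite{MSS}. For a vertex $v$ of $G_j$, let $v_1,v_2,v_3$ be its edges, indexed by colour. Let $\epsilon_v=\pm1$ record the vertex of $G_0$ below $v$.

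Let $U$ be the quotient of $\R^{E(G_m)}$ by the relations $v_1+v_2=v_3$, one for each vertex of $G_m$, with the quotient of the $\ell^1$ norm. For an edge $e$ of $G_j$ with $j\leq m$, let $\nu_e\in U$ be the average of its lifts to $G_m$. Then
$$\norm{\nu_e}\leq1,\qquad\nu_{v_1}+\nu_{v_2}=\nu_{v_3},\qquad2\nu_e=\nu_{e'}+\nu_{e''},$$
where in the last equation $j<m$ and $e',e''$ are the lifts of $e$ to $G_{j+1}$. The $\nu_e$ are rational vectors, so they generate a lattice $\Gamma\subset U$. Call an element of $\Gamma$ \emph{short} if its word length in these generators is at most a sufficiently large universal constant.

We use the unnormalized bar complex of $\Gamma$. Its simplex $[x_1|\dots|x_i]$ maps to the torus $U/\Gamma$ as the affine simplex with vertices $0,x_1,x_1+x_2,\dots$. Its edges are directed and labelled by elements of $\Gamma$. Put
$$\{x,y\}=[x|y]+[y|x],\qquad\zeta_j=\sum_{v\in G_j}\epsilon_v\{\nu_{v_1},\nu_{v_2}\}.$$

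\begin{lemma}\label{lem:bar}
There is an integer 3-chain $\beta$ with $\partial\beta=-\zeta_m$, all of whose simplices have short edge labels.
\end{lemma}
\begin{proof}
Write $\equiv$ for equality modulo boundaries of integer 3-chains with short edge labels. We claim that for any four generators $x,y,x',y'$,
\begin{equation}\label{eq:exchange}
\{x+x',y+y'\}-\{x,y\}-\{x',y'\}\equiv\{x+y,x'+y'\}-\{x,x'\}-\{y,y'\}.
\end{equation}
First let $x,y,x',y'$ be a basis of $\Z^4$. Since $\partial\{x,y\}=2([x]+[y]-[x+y])$, the difference of the two sides is a cycle. The cocycle $[p|q]\mapsto p\wedge q$ vanishes on this cycle. It is also injective on $H_2(\Z^4,\Z)=\bigwedge^2\Z^4$, where it acts as multiplication by $2$. So the cycle bounds a fixed 3-chain, and pushing that chain forward to $\Gamma$ proves \eqref{eq:exchange}.

Let $j<m$ and $\xi_j=\sum_{v\in G_j}\epsilon_v\{2\nu_{v_1},2\nu_{v_2}\}$. For a vertex $v$ of $G_j$ with lifts $v',v''$, apply \eqref{eq:exchange} to $(x,y,x',y')=(\nu_{v_1'},\nu_{v_2'},\nu_{v_1''},\nu_{v_2''})$. The right side is $\tau(v_3)-\tau(v_1)-\tau(v_2)$, where $\tau(e)=\{\nu_{e'},\nu_{e''}\}$ depends only on $e$. Multiply by $\epsilon_v$ and sum over $v$. The two ends of an edge have opposite signs, so the right sides cancel and $\xi_j\equiv\zeta_{j+1}$. The same argument with $x=x'=\nu_{v_1}$ and $y=y'=\nu_{v_2}$ gives $\xi_j\equiv2\zeta_j$. Hence $\zeta_m\equiv2^m\zeta_0=0$.
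\end{proof}

\subsection{Promoting the chain to a 3-manifold}
\begin{construction}\label{con:M0}
Let $B$ be a triangular prism with each vertical edge collapsed to a point. It is a ball with three vertices $p_0,p_1,p_2$, two triangular faces and three bigon faces. Label the top triangle $[x|y]$ using the vertex order $p_0,p_1,p_2$, and label the bottom triangle $[y|x]$ using the order $p_2,p_1,p_0$. The boundary of each bigon is then a directed loop with two equal labels. These are $x$, $y$ and $x+y$ for the bigons $D_1$, $D_2$ and $D_3$ respectively. Orient the bigons by these loops, and orient $B$ so that
$$\partial B=\{x,y\}-D_1-D_2+D_3.$$

For each vertex $v$ of $G_m$ take a copy $B_v$ of $B$, with $x=\nu_{v_1}$, $y=\nu_{v_2}$ and orientation $\epsilon_v$. For each edge $e=vw$ of colour $i$, glue the bigons $D_i$ of $B_v$ and $B_w$ by the identity, and call the resulting disk $D_e$. Add one oriented tetrahedron for each simplex of $\beta$, counted with multiplicity. By including cancelling pairs of tetrahedra, arrange that every generator $\nu_e$ labels some edge. Since $\partial\beta+\zeta_m=0$, the triangular faces can be glued in pairs with equal labels and opposite orientations. Call the result $P$. The gluings preserve the directions of edges, so $P$ is an oriented 3-manifold away from its vertices.

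The dual graph of the cells $B_v$ and the disks $D_e$ is a copy of $G_m$. Let $\Omega$ be a regular neighbourhood of it, chosen in the same way in every $B_v$. We define a map $f:P\setminus\intr\Omega\to U/\Gamma$. On tetrahedra and triangles it is the affine map given by the labels. On $B_v\setminus\intr\Omega$, first retract onto the two triangles, using one fixed Lipschitz retraction that takes each punctured bigon to its boundary.

After a small homotopy, $f=0$ on small cone neighbourhoods of the vertices. Replace the union of these neighbourhoods with a connected oriented 3-manifold $Z_0$ having the same boundary, for example a connected sum of handlebodies, and put $f=0$ on $Z_0$. We obtain a closed connected oriented 3-manifold $M_0\supset\Omega$ and a map $f:W_0\to U/\Gamma$, where $W_0=M_0\setminus\intr\Omega$.
\end{construction}

The \emph{period} of a loop in $W_0$ is the class of its image in $\pi_1(U/\Gamma)=\Gamma$. The boundary of the meridian disk $D_e'=D_e\cap\Omega$ has period $2\nu_e$.

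The handlebody $\Omega$ is an $n$-fold cover of the fixed genus two handlebody $\Omega_0$ associated with $G_0$. Lift a fixed smooth metric from $\Omega_0$, and extend the smooth structure and the metric over $M_0$. Call the extended metric $g_*$. On $\partial\Omega\cap B_v$, the map $f$ is a fixed map to $\R^2/\Z^2$ followed by $(s,t)\mapsto s\nu_{v_1}+t\nu_{v_2}$. So $f|_{\partial\Omega}$ is $C$-Lipschitz. After a $C^0$-small perturbation, $f$ is smooth, and in a thin collar of $\partial\Omega$ it is constant in the normal direction and has derivative bounded by $C$. By enlarging $g_*$ away from $\Omega$, we arrange that
\begin{equation}\label{eq:df}
\norm{df(\xi)}\lesssim|\xi|_{g_*}\qquad\text{for all }\xi\in TW_0.
\end{equation}

\begin{lemma}\label{lem:Z}
There is a connected handlebody $Z\subset\intr W_0$ such that:
\begin{enumerate}
\item $f|_Z$ lifts to a map $\tilde f:Z\to U$ with $\|\tilde f\|\lesssim1$;
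\item every point of $M_0$ is within $g_*$-distance $C$ of $Z$;
\item $|H_1(M_0,Z;\Z)|\leq2^{6n}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a base point in $Z_0$. Call a path in $\intr W_0$ starting there \emph{confined} if $f$ lifts along it to a path in a ball of universal radius about $0\in U$. Every point of $\intr W_0$ is the endpoint of a confined path: travel through $Z_0$ and then through a single cell.

Each edge $\alpha$ of $P$, closed up through $Z_0$, gives a confined loop $\gamma_\alpha$ whose period is the label of $\alpha$. These loops generate $H_1(M_0,Z_0;\Z)\cong H_1(P,P^{(0)};\Z)$. For each edge $e$ of $G_0,\dots,G_m$, choose one of them with label $\nu_e$ and call it $\gamma_e$. Consider the following finite collection of based loops:
\begin{itemize}
\item loops in $Z_0$ generating $H_1(Z_0,\Z)$;
\item $\gamma_\alpha w_\alpha^{-1}$ for each edge $\alpha$ of $P$, where $w_\alpha$ is a word of bounded length in the $\gamma_e$ with the same period as $\gamma_\alpha$;
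\item $\gamma_\alpha\gamma_e^{-1}$ whenever $\alpha$ is a side of $D_e$;
\item $\gamma_e^2\gamma_{e'}^{-1}\gamma_{e''}^{-1}$ for each edge $e$ of $G_0,\dots,G_{m-1}$.
\end{itemize}
The words $w_\alpha$ exist because all labels are short. Each loop in the collection is confined and has period zero. Add confined paths to the points of a finite 1-dense subset of $\intr W_0$. Perturb all these curves to be embedded and disjoint away from the base point, and let $Z$ be a thin regular neighbourhood of their union. Then (1) and (2) hold.

The group $H_1(M_0,Z;\Z)$ is generated by the $\gamma_e$. They satisfy $2\gamma_e=\gamma_{e'}+\gamma_{e''}$ below level $m$, and $2\gamma_e=0$ at level $m$ because of the disk $D_e$. Carrying from level $0$ upwards, we can write any element with coefficients in $\{0,1\}$. There are $3(1+2+\dots+2^m)<6n$ generators, which proves (3).
\end{proof}

\subsection{Dehn surgery}
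We have no control on $H_1(M_0,\Z)$ itself, but the excess can be removed inside $Z$.

\begin{lemma}\label{lem:surgery}
Let $Z'$ be a compact connected codimension zero submanifold of a closed connected oriented 3-manifold $M_0$, and suppose that $q=|H_1(M_0,Z';\Z)|$ is finite. Then some sequence of Dehn surgeries inside $Z'$ produces a rational homology sphere $M$ with $|H_1(M,\Z)|\leq q^2$.
\end{lemma}
\begin{proof}
We keep the name $Z'$ for the surgered submanifold. By excision, the image $J$ of $H_1(Z',\Z)$ in the first homology of the ambient manifold has index $q$ at every stage. If $b_1>0$, then $Z'$ contains a knot of infinite order in homology. Its meridian is rationally trivial in the knot exterior, so an integer surgery on it lowers $b_1$. Thus we can reach a rational homology sphere. Among those we can reach, choose $M$ with $|H_1(M,\Z)|$ least.

Surgery on a framed link in $M$ with nonsingular rational linking matrix $A$ multiplies $|H_1|$ by $|\det A|$. This is because $A$ expresses the framing curves in terms of the meridians, which form a basis for the rational first homology of the exterior. Modulo $1$, the entries of $A$ are values of the linking form $\lambda$. They can be changed by arbitrary integers, by changing framings and adding clasps inside $Z'$.

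If $\lambda(x,x)\neq0$ for some $x\in J$, we can therefore realize $A=(s)$ with $0<s<1$, contradicting minimality. So $\lambda(x,x)=0$ on $J$. If now $\lambda(x,y)\neq0$ for some $x,y\in J$, we can realize $A=\left(\begin{smallmatrix}0&s\\s&0\end{smallmatrix}\right)$ with $0<s<1$, again a contradiction. Hence $J\subset J^\perp$. Since $\lambda$ is nondegenerate, $|J^\perp|=q$, and so $|H_1(M,\Z)|=q|J|\leq q^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
Let $Z'$ be obtained from $Z$ by removing a collar whose lines have $g_*$-length at most $1$. Lemmas~\ref{lem:Z} and~\ref{lem:surgery} give a rational homology sphere $M$ with $|H_1(M,\Z)|\leq2^{12n}$ that agrees with $M_0$ outside $Z'$.

Choose a smooth function $\chi:M\to[0,1]$ that equals $1$ outside $Z$, vanishes near $Z'$, and is monotone along the collar lines. Define a closed $U$-valued 1-form $\omega$ on $W$ to be $df$ outside $Z$, $d(\chi\tilde f)$ on the collar, and $0$ on $Z'$. For an arbitrary metric $g'$ on $M$ and a small $\delta>0$, put
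$$g_0=\chi^2g_*+d\chi^2+\delta(1-\chi)g'.$$
This metric equals $g_*$ outside $Z$. By \eqref{eq:df} and Lemma~\ref{lem:Z}(1),
\begin{equation}\label{eq:omega}
\norm{\omega(\xi)}\lesssim|\xi|_{g_0}\qquad\text{for all }\xi\in TW.
\end{equation}
For small $\delta$, the collar lines have length at most $3$ and $Z'$ has diameter at most $1$. Together with Lemma~\ref{lem:Z}(2), this proves (1).

For (2), we have $\vol(\Omega)=n\vol(\Omega_0)$. Let $u_v$ be the mean of $u$ on $\Omega\cap B_v$. The Poincar\'e inequalities on these pieces and on unions of two adjacent pieces give
$$\sum_v\int_{\Omega\cap B_v}|u-u_v|+\sum_{vw\in E(G_m)}|u_v-u_w|\lesssim\int_\Omega|du|.$$
Since the $G_m$ are expanders, $\min_t\sum_v|u_v-t|$ is at most a constant times the second sum. So $\min_t\int_\Omega|u-t|\lesssim\int_\Omega|du|$. Replacing $t$ with the mean of $u$ loses at most a factor of $2$.

For (3), we first push $\gamma$ out of $\intr\Omega$. Lift a fixed triangulation of $\Omega_0$ to $\Omega$. The Federer--Fleming projections \cite[4.2]{Federer}, applied in the simplices not contained in $\partial\Omega$, move the part of $\gamma$ in $\Omega$ into $\partial\Omega\cup\Omega^{(1)}$. The pair $(\Omega_0,\partial\Omega_0)$ is 1-connected, so a fixed Lipschitz homotopy rel $\partial\Omega_0$ moves $\Omega_0^{(1)}$ into $\partial\Omega_0$. This homotopy lifts to $\Omega$. We obtain $\gamma=\gamma'+\partial F$, with $\gamma'$ in $W$, $F$ in $\Omega$, and $\norm{\gamma'}+\norm F\lesssim\norm\gamma$.

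By \eqref{eq:omega} and the definition of the norm on $U$, we can write
$$\int_{\gamma'}\omega=\sum_{e\in E(G_m)}2x_e\nu_e\qquad\text{with}\qquad\sum_e|x_e|\lesssim\norm\gamma.$$
Put $F_\Omega=F+\sum_ex_eD_e'$ and $\gamma''=\gamma-\partial F_\Omega$. Both have mass $\lesssim\norm\gamma$. The cycle $\gamma''$ lies in $W$, and $\int_{\gamma''}\omega=0$.

The disks $D_e'$ generate $H_2(M,W;\R)=H_2(\Omega,\partial\Omega;\R)$, and satisfy $D'_{v_1}+D'_{v_2}=D'_{v_3}$ there. Since $H_1(M,\R)=0$, the rule $\nu_e\mapsto[\partial D_e']$ defines a surjection $U\to H_1(W,\R)$. Its composition with integration of $\omega$ is multiplication by $2$. So integration of $\omega$ is injective on $H_1(W,\R)$, and $\gamma''$ bounds in $W$. In the compact manifold $W$, real boundaries satisfy a linear filling inequality with some constant, by the deformation theorem and finite dimensional linear algebra. This provides $F_W$.
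\end{proof}

\subsection{Inflating the handlebody}
We now scale up $\Omega$, except along a thin graph that preserves the diameter. Controlling distances by a thin graph is a familiar device; see for example Ferry--Okun \cite{FO}.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Take $(M,g_0)$ from Proposition~\ref{prop:model}. All integrals below refer to $g_0$. Increase $C_M$ so that $C_M\geq1$ and $\int_M|u|\leq C_M\int_M|du|$ whenever $u$ has mean zero on $\Omega$. Put $K=C_M$. Let $\Theta$ be a union of shortest geodesics from one point to the points of a finite $1/K$-dense set. Choose an increasing sequence of smooth functions $\rho_i:M\to[1,K]$ that equal $1$ on $W\cup\Theta$ and converge to $K$ at every other point. Let $g_i=\rho_i^2g_0$.

Every point is within $g_i$-distance $1$ of $\Theta$, so $\diam(M,g_i)\lesssim1$. For large $i$ we have $\vol(M,g_i)\gtrsim K^3n$. Passing from $g_0$ to $g_i$ does not decrease lengths, multiplies areas by at most $K^2$, and leaves areas in $W$ unchanged. So Proposition~\ref{prop:model}(3) gives $h_1(M,g_i)\gtrsim K^{-2}$.

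It remains to show that $h:=\liminf_i h_2(M,g_i)\gtrsim K^{-1}$. The number $h$ is finite, because the $g_i$ are $K$-bilipschitz to $g_0$. Pass to a subsequence along which $h_2(M,g_i)\to h$. By the description of $h_2$ in Section~\ref{sec:cheeger}, there are smooth functions $u_i$ with
$$\int_\Omega u_i=0,\qquad\int_M\rho_i^3|u_i|=1,\qquad\int_M\rho_i^2|du_i|\leq2h_2(M,g_i).$$
We use standard facts about functions of bounded variation \cite[Chapter 3]{AFP}. A subsequence of the $u_i$ converges in $L^1$ to such a function $u$, with
$$\int_\Omega u=0\qquad\text{and}\qquad K^3\int_\Omega|u|+\int_W|u|=1.$$
By monotonicity of the $\rho_i$ and lower semicontinuity, $\int\rho_j^2\,d|Du|\leq2h$ for every $j$. The measure $|Du|$ vanishes on the one-dimensional set $\Theta$. Letting $j\to\infty$, we find $K^2|Du|(\intr\Omega)\leq2h$ and $|Du|(M)\leq2h$. The Poincar\'e inequalities on $\Omega$ and on $M$ extend to functions of bounded variation, and give
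$$1\leq CK^3|Du|(\intr\Omega)+K|Du|(M)\leq2(C+1)Kh.$$

Therefore, for large $i$, the metric $g_i$ satisfies
$$h_0h_1h_2\vol(M)\gtrsim K^{-2}\cdot K^{-1}\cdot K^3n=n,$$
while $|H_1(M,\Z)|\leq2^{12n}$. Given $R\geq1$, take $n$ to be a power of $2$ between $CR$ and $2CR$ for a sufficiently large $C$.
\end{proof}

\section{Questions}\label{sec:questions}

\begin{question}
What is the best dependence on $a$ and $b$ in Theorem~\ref{thm:spectral}?
\end{question}
The dependence on the volume is optimal by Corollary~\ref{cor:growth}. We do not claim that the factor $a^{3/2}b/\log(2/(ab))$ is.

\begin{question}
Is the first inequality of Theorem~\ref{thm:exp} still sharp among hyperbolic 3-manifolds?
\end{question}
The examples of Section~\ref{sec:examples} rely on the freedom to scale lengths and areas independently, which is not available in constant curvature.

\begin{question}
Is there a version of Theorem~\ref{thm:spectral} for manifolds with $b_1>0$, in which the Betti number and the regulator of \cite{BSV} appear alongside the torsion?
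\end{question}

\begin{thebibliography}{AAGLZ24}

\bibitem[AAGLZ24]{AAGLZ} A. Abdurrahman, A. Adve, V. Giri, B. Lowe and J. Zung, \emph{Hyperbolic 3-manifolds with uniform spectral gap for coclosed 1-forms}, arXiv:2404.19039.

\bibitem[AFP00]{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem[BDG18]{BDG} J.-D. Boissonnat, R. Dyer and A. Ghosh, \emph{Delaunay triangulation of manifolds}, Found. Comput. Math. 18 (2018).

\bibitem[BFT17]{BFT} I. Benjamini, H. Finucane and R. Tessera, \emph{On the scaling limit of finite vertex transitive graphs with large diameter}, Combinatorica 37 (2017).

\bibitem[BSV16]{BSV} N. Bergeron, M. H. \c{S}eng\"un and A. Venkatesh, \emph{Torsion homology growth and cycle complexity of arithmetic manifolds}, Duke Math. J. 165 (2016).

\bibitem[BV13]{BV} N. Bergeron and A. Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu 12 (2013).

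\bibitem[Fed69]{Federer} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[FO95]{FO} S. Ferry and B. Okun, \emph{Approximating topological metrics by Riemannian metrics}, Proc. Amer. Math. Soc. 123 (1995).

\bibitem[Gra84]{Grayson} D. Grayson, \emph{Reduction theory using semistability}, Comment. Math. Helv. 59 (1984).

\bibitem[Gro10]{Gromov} M. Gromov, \emph{Singularities, expanders and topology of maps. Part 2}, Geom. Funct. Anal. 20 (2010).

\bibitem[KL25]{KL} B. Klartag and J. Lehec, \emph{Affirmative resolution of Bourgain's slicing problem using Guan's bound}, Geom. Funct. Anal. 35 (2025).

\bibitem[MSS15]{MSS} A. Marcus, D. Spielman and N. Srivastava, \emph{Interlacing families I: bipartite Ramanujan graphs of all degrees}, Ann. of Math. 182 (2015).

\bibitem[RR23]{RR} V. Reis and T. Rothvoss, \emph{The subspace flatness conjecture and faster integer programming}, arXiv:2303.14605.

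\bibitem[RS24]{RS} O. Regev and N. Stephens-Davidowitz, \emph{A reverse Minkowski theorem}, Ann. of Math. 199 (2024); arXiv:1611.05979.

\bibitem[Rud26]{Rudd} C. G. Rudd, \emph{Filling 1-cycles, 2-cycle complexity, and torsion growth}, arXiv:2607.13736.

\bibitem[Sch86]{Schrijver} A. Schrijver, \emph{Theory of linear and integer programming}, Wiley, 1986.

\bibitem[Zam18]{Zamora} S. Zamora, \emph{Fundamental groups and group presentations with bounded relator lengths}, arXiv:1807.08827.

\bibitem[Zun24]{Zung} J. Zung, \emph{Expansion and torsion homology of 3-manifolds}, arXiv:2405.04846.

\end{thebibliography}
\end{document}
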